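# The Berezinskii–Kosterlitz–Thouless phase of the weakly interacting two-dimensional Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the repulsive Bose gas in the two-dimensional continuum has a phase with algebraically decaying correlations. Fix any positive temperature and chemical potential. For every sufficiently small coupling $g>0$, the one-particle density matrix obeys power-law lower and upper bounds, uniformly in the volume. Both exponents are of order $g$. The proof uses the duplicate-variable comparison method of Ginibre and Wells.

## 1. Results

Let $v:\mathbb R^2\to[0,\infty)$ be measurable, even, bounded and compactly supported, and bounded below by a positive constant near $0$. On the bosonic Fock space over $\Lambda=(\mathbb R/L\mathbb Z)^2$, consider
$$H=\sum_i(-\Delta_i-\mu)+g\sum_{i<j}v(p_i-p_j).$$
Let $Z=\operatorname{Tr}e^{-\beta H}$, and let $\gamma(\xi,\eta)=\langle a_\xi^*a_\eta\rangle$ be the one-particle density matrix of the Gibbs state. It is nonnegative and symmetric.

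For $\mu<0$, $\gamma$ decays exponentially [1, Theorem 6.3.17]. The theory of Berezinskii, Kosterlitz and Thouless (BKT) predicts a second phase, in which $\gamma$ decays as a power [2, 3]. We prove that this phase exists.

**Theorem 1.** Fix $v$, $\beta>0$ and $\mu>0$. There are $g_0,c,C>0$ such that the following holds for all $0<g\le g_0$, all $L$, and all $\xi,\eta\in\Lambda$ whose distance $r$ satisfies $C\le r\le L/C$:

(a) $\displaystyle\gamma(\xi,\eta)\ge \frac cg\, r^{-Cg}$;

(b) $\displaystyle\int_{|\xi'-\xi|\le1}\int_{|\eta'-\eta|\le1}\gamma(\xi',\eta')\,d\eta'\,d\xi'\le \frac Cg\, r^{-cg}$.

The particle density lies between $c/g$ and $C/g$.

The coupling does not depend on $L$, so these bounds hold in the thermodynamic limit of a fixed interacting gas. The main result is (a). We do not treat hard cores or locate the critical temperature, and $g_0$ depends on $\beta$ and $\mu$.

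### Previous results

For the two-dimensional gas, Hohenberg [4] excluded condensation at positive temperature. Seiringer and Ueltschi [5] proved exponential decay in the dilute gas down to the predicted critical temperature, to leading order. Estimates of the free energy were obtained in [6, 7]. In three dimensions, a recent OpenAI preprint [8] proves condensation of the dilute hard-sphere gas at positive temperature. I know of no previous power-law lower bound for the interacting two-dimensional Bose gas in the thermodynamic limit, at any positive temperature.

For the classical XY and Villain models, the BKT phase was established by Fröhlich and Spencer [9]. Park and Wu [10] obtained precise asymptotics for the Villain model. Dario and Garban [11] used Wells' inequality to prove the BKT phase of the XY model on Bernoulli percolation clusters. With van Engelenburg, they extended this to the Villain model [12].

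We need a version for dependent holes. Call a random set $B$ **$\delta$-sparse** if $\mathbb P(X\subset B)\le\delta^{|X|}$ for every finite set $X$. The Villain two-point function of a finite graph with oriented edge set $E$, at coupling $K$, is
$$\sum_{j\in\mathbb Z^E:\ \operatorname{div}j=\delta_x-\delta_y}e^{-|j|^2/2K}\Big/\sum_{j\in\mathbb Z^E:\ \operatorname{div}j=0}e^{-|j|^2/2K}.$$
We set it to $0$ if $x$ or $y$ is not a vertex.

**Theorem 2.** There are absolute constants $K_0,\delta_0,C>0$ with the following property. Let $x\ne y\in\mathbb Z^2$, $D=|x-y|$, and $V=\{u\in\mathbb Z^2:|u-x|\le100D\}$. Let $B\subset V$ be $\delta_0$-sparse, and let $G_B$ be the Villain two-point function of the graph induced by $V\setminus B$. If $K\ge K_0$, then
$$\mathbb E\,G_B(x,y)\ge\tfrac12(1+D)^{-C/K}.$$

No independence or stochastic domination is assumed. The proof does not use [9].

### Method

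Wells' method, presented by Madrid, Simon and Wells [13] and based on Ginibre [14], compares models with different a priori measures. One takes a copy of each and passes to sums and differences.

In Section 2 we apply this idea to Haar measures on groups of currents. The resulting comparison lets us replace an integer variable by a real one, at the price of a small probability of freezing it. Iterating this proves Theorem 2. Sections 4–6 then show that the Bose gas dominates a Villain model with $K$ of order $1/g$ and sparse holes.

## 2. Comparison of a priori measures

Fix a finite graph, vertices $x\neq y$, and $K>0$. Put $\rho=\delta_x-\delta_y$. For a closed subgroup $\mathcal L\subset\mathbb R^E$ with Haar measure $dj$, set
$$\Theta_{\mathcal L}(u)=\int_{\mathcal L}e^{-|j+u|^2/2K}\,dj.$$
For lattices, the following duplicate-variable inequality is due to Regev and Stephens-Davidowitz [15].

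**Lemma 3.** With $\Theta=\Theta_{\mathcal L}$, for all $u,u'\in\mathbb R^E$,
$$\Theta(0)\,[\Theta(u+u')+\Theta(u-u')]\ge2\,\Theta(u)\Theta(u').$$

*Proof.* First let $\mathcal L$ be discrete. The map $(j,j')\mapsto(j+j',j-j')$ is a bijection from $\mathcal L^2$ onto the pairs congruent modulo $2\mathcal L$. Hence
$$\Theta(a)\Theta(b)=\sum_{c\in\mathcal L/2\mathcal L}\theta_c(a+b)\theta_c(a-b),\qquad\theta_c(a)=\sum_{j\in c}e^{-|j+a|^2/4K}.$$
The difference of the two sides in the lemma is therefore $\sum_c[\theta_c(u+u')-\theta_c(u-u')]^2$.

A general $\mathcal L$ is the orthogonal sum of a subspace and a discrete group. Integrating over the subspace reduces to the discrete case. ∎

For a closed subgroup $\mathcal M\subset\mathbb R^E$, let $\mathcal M_0$ be its divergence-free part. If some $J\in\mathcal M$ has divergence $\rho$, put
$$G(\mathcal M)=\Theta_{\mathcal M_0}(J)/\Theta_{\mathcal M_0}(0).$$
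This does not depend on the choice of $J$. If there is no such $J$, put $G(\mathcal M)=0$. The Villain two-point function is $G(\mathbb Z^E)$. Lemma 3 gives, for every $u\in\mathbb R^E$,
$$\tfrac12\,[\Theta_{\mathcal M_0}(u+J)+\Theta_{\mathcal M_0}(u-J)]\ge G(\mathcal M)\,\Theta_{\mathcal M_0}(u).\tag{1}$$

**Lemma 4.**

(a) If $\mathcal M'\subset\mathcal M$ are closed subgroups, then $G(\mathcal M')\le G(\mathcal M)$. In particular, $G(\mathcal M)\ge G(\mathbb ZJ)=e^{-|J|^2/2K}$.

(b) If $0\ne w\in\mathcal M_0$ and $5e^{-2\pi^2K/|w|^2}\le\varepsilon\le1$, then
$$G(\mathcal M)\ge(1-\varepsilon)\,G(\mathcal M+\mathbb Rw)+\varepsilon\,G(\mathcal M\cap w^\perp).$$

*Proof.* We may assume that $J$ exists, since otherwise all terms vanish. Let $I_0(\varphi)$ and $I_1(\varphi)$ be the integrals of $\varphi(j)e^{-|j|^2/2K}$ over $\mathcal M_0$ and $J+\mathcal M_0$. If $\varphi\ge0$ is bounded, even and invariant under translation by $\mathcal M'$, then
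$$I_1(\varphi)\ge G(\mathcal M')\,I_0(\varphi).\tag{2}$$
Indeed, either $G(\mathcal M')=0$ or we can choose $J\in\mathcal M'$. In the second case, multiply (1) for $\mathcal M'$ by $\varphi(u)$ and integrate over $u\in\mathcal M_0/\mathcal M_0'$. Taking $\varphi=1$ proves (a).

For (b), Poisson summation gives
$$\vartheta(j):=\frac{\sum_{n\in\mathbb Z}e^{-|j+nw|^2/2K}}{\int_{\mathbb R}e^{-|j+tw|^2/2K}dt}=\sum_{n\in\mathbb Z}e^{-2\pi^2Kn^2/|w|^2}\cos\frac{2\pi n\langle j,w\rangle}{|w|^2}.$$
By hypothesis, $|\vartheta-1|\le\varepsilon/2$. Write $1=\varphi_++\varphi_-$ with $\varphi_+=(1-\varepsilon/2)/\vartheta$. Then $0\le\varphi_-\le\varepsilon$.

The group $\mathcal M+\mathbb Rw=\mathcal M+[0,1]w$ is closed. Summing first over cosets of $\mathbb Zw$ shows that the factor $1/\vartheta$ replaces summation over $\mathbb Zw$ by integration over $\mathbb Rw$. Thus
$$I_1(\varphi_+)=G(\mathcal M+\mathbb Rw)\,I_0(\varphi_+).$$
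By (2), $I_1(\varphi_-)\ge G(\mathcal M\cap w^\perp)I_0(\varphi_-)$. Adding gives (b) with $\varepsilon$ replaced by $I_0(\varphi_-)/I_0(1)\le\varepsilon$. By (a), the right side of (b) is nonincreasing in $\varepsilon$. ∎

## 3. Proof of Theorem 2

Constants in this section are absolute, and $\mathbb D(z,r)$ is a closed Euclidean disc. We use the multiscale device of removing isolated defects, familiar from the work of Fröhlich–Spencer and of Gács.

### States and moves

Identify each face of $\mathbb Z^2$ with its centre. For an oriented edge $e$, let $e^*$ be the segment from its right face to its left face. For a function $h$ on faces, let $dh(e)$ be its increment along $e^*$. Then $\operatorname{div}dh=0$.

A *state* consists of a set $Y$ of edges, with finite complement, and a set $R$ of faces. Define
$$\mathcal M(Y,R)=\{j:\ j|_Y=0,\ \ j\equiv dh\bmod1\text{ for some }\mathbb R/\mathbb Z\text{-valued }h\text{ with }h|_R=0\}.$$
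This group is closed, because the space of functions $h$ is compact. Write $G(Y,R)=G(\mathcal M(Y,R))$.

Initially, $Y$ consists of the edges with an endpoint outside $V\setminus B$, and $R$ contains all faces. Then $G(Y,R)=G_B(x,y)$. By Lemma 4(a), enlarging $Y$ cannot increase $G$.

Suppose that any two faces of $S\subset R$ are joined by a dual path crossing only edges of $Y$. Suppose also that $\psi\not\equiv0$ is a finitely supported real function on faces with
$$\psi|_S=1,\qquad\psi|_{R\setminus S}=0,\qquad d\psi|_Y=0.\tag{3}$$
Then $w=d\psi\in\mathcal M(Y,R)_0$. Moreover,
$$\mathcal M(Y,R)+\mathbb Rw\supset\mathcal M(Y,R\setminus S).$$
Indeed, the function $h$ of an element on the right is constant on $S$, and subtracting a multiple of $\psi$ removes that constant. So for $5e^{-2\pi^2K/|w|^2}\le\varepsilon\le1$, Lemma 4 gives
$$G(Y,R)\ge(1-\varepsilon)\,G(Y,R\setminus S)+\varepsilon\,G(Y\cup\operatorname{supp}w,R).\tag{4}$$

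A *move* uses a fresh independent coin with failure probability $\varepsilon$. On success it removes $S$ from $R$. On failure it adds $\operatorname{supp}w$ to $Y$. By (4), moves do not increase $\mathbb EG(Y,R)$.

### The preliminary stage

Give every face a coin with failure probability $\varepsilon_*=5e^{-\pi^2K/2}$. Go through the faces with all corners in $V$, in a fixed order. If none of the four edges of a face $f$ currently lies in $Y$, make the move with $S=\{f\}$ and $\psi=1_f$.

Let $B_0$ consist of the sites outside $V\setminus B$ and the lower left corners of all faces whose coins show failure. For a large integer $N_0$, put
$$N_k=2^kN_0,\qquad r_0=1,\qquad r_{k+1}=N_kr_k.$$
Stage $k$ will produce a set $B_{k+1}\subset B_k$, some discs called *$k$-holes*, and a map $F_{k+1}:\mathbb R^2\to\mathbb R^2$. We maintain two properties.

- **(I$_k$)** Every face of $R$ lies in some $\mathbb D(z,2r_k)$ with $z\in B_k$. For each $e\in Y$, the segment $e^*$ lies in such a disc or in an $i$-hole with $i<k$.
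- **(II$_k$)** The map $F_k$ is $2$-Lipschitz, is constant on each $i$-hole with $i<k$, and satisfies $|F_k(p)-p|\le r_k$.

Both hold for $k=0$ after the preliminary stage, with $F_0=\mathrm{id}$.

### Stage $k$

Call $z\in B_k$ *isolated* if $B_k\cap\mathbb D(z,r_{k+1})\subset\mathbb D(z,20r_k)$. Sites outside $V$ are never isolated. By a fixed rule, choose a maximal set of isolated points at mutual distances greater than $20r_k$, and call these points *centres*. Their mutual distances then exceed $r_{k+1}$.

For each centre $z$, declare $\mathbb D(z,22r_k)$ a $k$-hole. Add to $Y$ every edge $e$ with $e^*$ in this hole, and let $S$ be the set of faces of $R$ in it. Put
$$\psi(p)=\chi(|F_k(p)-z|),$$
where $\chi=1$ on $[0,23r_k]$, $\chi=0$ on $[r_{k+1}/8,\infty)$, and $\chi(t)$ is affine in $\log t$ in between.

The function $\psi$ equals $1$ on the new hole and is constant on each older hole. The dual segments of $\operatorname{supp}d\psi$ lie in $\mathbb D(z,r_{k+1}/4)$. Hence (I$_k$) and isolation give (3), and moves at different centres do not interfere.

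The gradient of $\psi$ is supported in $22r_k\le|p-z|\le r_{k+1}/4$, where it is at most $C/(|p-z|\log N_k)$. Therefore
$$|d\psi|^2\le C/\log N_k.$$
For large $K_0$ we may thus make the move with $\varepsilon=N_k^{-4}$. Index the coins of this stage by $r_k\mathbb Z^2$, and let each centre use the coin of a nearest grid point. Obtain $B_{k+1}$ from $B_k$ by deleting the points within $20r_k$ of a successful centre. Then (I$_{k+1}$) holds.

Let $\Phi_k$ be the identity outside the discs $\mathbb D(z,r_{k+1}/2)$ about the centres. Inside each such disc, let it act on the radius by
$$t\mapsto(t-23r_k)_+/(1-46/N_k).$$
Put $F_{k+1}=\Phi_k\circ F_k$. This map is constant on each hole made so far, and $|F_{k+1}(p)-p|\le24r_k$. Its Lipschitz constant is at most $\prod_i(1-46/N_i)^{-1}\le2$. This gives (II$_{k+1}$).

### The surviving defects are rare

Let $u_1,\dots,u_m\in\mathbb R^2$ be at distance at least $10r_k$ from each other and from $\mathbb Z^2\setminus V$. We claim that
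$$\mathbb P\big(B_k\text{ meets every }\mathbb D(u_i,r_k)\big)\le N_k^{-6m}.\tag{5}$$
For $k=0$ the probability is at most $[5(\delta_0+\varepsilon_*)]^m$. So (5) holds if $\delta_0$ and $K_0$ are chosen suitably after $N_0$.

Suppose that $B_{k+1}$ meets $\mathbb D(u_i,r_{k+1})$. Then one of the following occurs in $\mathbb D(u_i,2r_{k+1})$:

- there are two points of $B_k$ more than $20r_k$ apart;
- there is a failed centre.

Round these points to $r_k\mathbb Z^2$. There are at most $CN_k^4$ choices in the first case and $CN_k^2$ in the second. The rounded points, for all $i$ together, satisfy the hypotheses of (5) at level $k$. The coins of stage $k$ are independent of $B_k$. So the probability at level $k+1$ is at most
$$\big(CN_k^4N_k^{-12}+CN_k^2N_k^{-6}N_k^{-4}\big)^m\le N_{k+1}^{-6m}$$
for large $N_0$. This proves (5).

Choose $n$ with $r_n\le D<r_{n+1}$, and perform the stages $k<n$. Consider the event that

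- $B_k$ misses $\mathbb D(x,2r_{k+1})\cup\mathbb D(y,2r_{k+1})$ for each $k<n$, and
- $B_n$ misses $\mathbb D(x,20D)$.

By (5) and a covering argument, it has probability at least $1-C\sum_kN_k^{-4}\ge\frac12$. We now work on this event.

### A current of logarithmic energy

Put $\varrho(p)=\operatorname{dist}(p,\{x,y\})$. Then
$$|F_n(p)-p|\le\varrho(p)/2.\tag{6}$$
To see this, let $k<n$ be the last index with $F_{k+1}(p)\ne F_k(p)$, if there is one. The point $F_k(p)$ is within $r_{k+1}/2$ of $B_k$, so $\varrho(p)\ge r_{k+1}$. Also $|F_n(p)-p|\le24r_k$.

Identify $\mathbb R^2$ with $\mathbb C$. On $\mathbb D(x,2D)\setminus\{x,y\}$, let
$$\theta(p)=\frac1{2\pi}\arg\frac{p-x}{p-y}\in\mathbb R/\mathbb Z.$$
Outside this disc, multiply the principal branch by a cutoff vanishing outside $\mathbb D(x,3D)$. We can arrange that $|\nabla\theta|\le C/\varrho$.

Let $h=\theta\circ F_n$, and let $J(e)$ be the increment of a continuous real lift of $h$ along $e^*$. The divergence of $J$ at a site is the winding number of $h$ around the dual square of that site. By (6), the linear homotopy from $F_n$ to the identity avoids $x$ and $y$ on every dual segment. Hence $\operatorname{div}J=\rho$.

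The function $h$ is constant on each hole and vanishes outside $\mathbb D(x,4D)$. By (I$_n$), $J\in\mathcal M(Y,R)$. By (6) and (II$_n$),
$$|J(e)|\le C/\operatorname{dist}(e^*,\{x,y\}).$$
So $|J|^2\le C\log(1+D)$, and Lemma 4(a) gives $G(Y,R)\ge(1+D)^{-C/K}$ on our event. No step increased $\mathbb EG(Y,R)$, so Theorem 2 follows. ∎

## 4. Density estimates and the upper bound

From now on constants may depend on $v,\beta,\mu$, but not on $g$ or $L$. We take $L$ large and $g\le1$.

Choose $\ell_0$ so large that:

- $v$ vanishes outside the disc of radius $\ell_0/4$;
- a square of side $\ell_0/2$ supports a smooth real function $f$ with $\|f\|_2=1$ and $\|\nabla f\|_2^2\le\mu/4$.

Divide $\Lambda$ into square cells $Q_x$ of side $\ell\in[\ell_0,2\ell_0]$, indexed by the sites of a discrete torus. Write $\|x-x'\|$ for the sup-distance between sites, and $x\sim y$ for nearest neighbours. Let $Q_x^r$ be the open square of side $(2r+1)\ell$ concentric with $Q_x$. Let $n_x$ count the particles in $Q_x$.

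Subdividing a cell into small squares shows that any $n$ points in it satisfy
$$\sum_{i<j}v(p_i-p_j)\ge cn^2-Cn.\tag{7}$$
In particular, the Gibbs states below have finite energy, entropy and particle-number moments. For a function $\tilde\mu$ on $\Lambda$, define $H_{\tilde\mu}$ and $Z_{\tilde\mu}$ by using $\tilde\mu$ as the chemical potential.

**Lemma 5.** If $\mu/2\le\tilde\mu\le\mu+1$, then $c/g\le\langle n_x\rangle_{\tilde\mu}\le C/g$ for every $x$.

*Proof.* Let $\Gamma$ be the Gibbs state of $H_{\tilde\mu}$, and $\tilde\gamma$ its one-particle density matrix. The state $\Gamma$ minimizes the free energy.

*Lower bound.* Centre $f$ in $Q_x$. The unitary shift $a_p\mapsto a_p+sf(p)$ preserves entropy, so it cannot lower the energy. Since $\Gamma$ commutes with particle number, there is no term linear in $s$. The coefficient of $s^2$ gives
$$0\le\|\nabla f\|_2^2-\int\tilde\mu f^2+g\iint v(p-p')\big[f(p)^2\tilde\gamma(p',p')+f(p)f(p')\tilde\gamma(p,p')\big].$$
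By Cauchy–Schwarz, the second term in brackets contributes at most as much as the first. Hence $\mu/4\le2g\|v\|_\infty\langle n_x\rangle_{\tilde\mu}$.

*Upper bound.* Let $x$ maximize $\langle n_x\rangle_{\tilde\mu}$, with maximum $\bar n$. Choose smooth $\chi_1,\chi_2$ with uniformly bounded gradients and $\chi_1^2+\chi_2^2=1$, where $\chi_2=1$ on $Q_x$ and $\chi_2$ is supported in $Q_x^1$.

We use Fock-space localization [16]. The isometry $\phi\mapsto\chi_1\phi\oplus\chi_2\phi$ embeds Fock space in the tensor product of two copies. The two marginals $\Gamma_1,\Gamma_2$ of $\Gamma$ have the reduced density matrices of $\Gamma$, multiplied by $\chi_1$ or $\chi_2$ in each variable.

Entropy is subadditive, so $S(\Gamma)\le S(\Gamma_1)+S(\Gamma_2)$. By the IMS formula, the kinetic energies satisfy $T(\Gamma_1)+T(\Gamma_2)\le T(\Gamma)+C\bar n$. Write $I$ for interaction energy and $N$ for mean particle number. Since $N(\Gamma_2)\le9\bar n$, comparing the free energies of $\Gamma$ and $\Gamma_1$ gives
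$$I(\Gamma)-I(\Gamma_1)\le C\bar n-\big[T(\Gamma_2)+N(\Gamma_2)-\beta^{-1}S(\Gamma_2)\big].$$
The bracket is at least the grand potential of the ideal Dirichlet gas in $Q_x^1$ at chemical potential $-1$, which is at least $-C$. By (7) and Jensen's inequality, the left side is at least $g(c\bar n^2-C\bar n)$. Thus $\bar n\le C/g$. ∎

This proves the density statement in Theorem 1. Differentiating $\log Z_{\tilde\mu}$ along a segment of chemical potentials also gives
$$\frac{Z_{\mu+\phi}}Z\le\exp\Big(\frac Cg\sum_x\sup_{Q_x}\phi\Big)\quad(0\le\phi\le1),\qquad\frac{Z_{\mu-\frac\mu21_{Q_X}}}Z\le e^{-c|X|/g},\tag{8}$$
where $Q_X=\bigcup_{x\in X}Q_x$.

**Proof of Theorem 1(b).** We use the complex gauge transformation of McBryan–Spencer and Koma–Tasaki [17]. Let $f_\xi,f_\eta$ be the normalized indicators of the two unit discs, and put $O=a^*(f_\xi)a(f_\eta)$.

For a small constant $\lambda$, choose a smooth function $\phi$ that vanishes on the first disc, equals $\lambda g\log r$ for $|p-\xi|\ge r/2$, and satisfies $|\nabla\phi(p)|\le C\lambda g/(1+|p-\xi|)$. Put $\Phi=\sum_i\phi(p_i)$ and $s=gr^{\lambda g}$.

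The self-adjoint part of $e^\Phi(H-sO)e^{-\Phi}$ is
$$H-\sum_i|\nabla\phi(p_i)|^2-g\operatorname{Re}O\ \ge\ H_{\tilde\mu},$$
where $\tilde\mu-\mu$ is $|\nabla\phi|^2$ plus $g$ times the indicator of the two discs.

In each particle-number sector, the Trotter formula and Hölder's inequality bound the trace of the semigroup by that of its self-adjoint part. Also, every term of the Dyson expansion in $sO$ is nonnegative. With (8), these facts give
$$1+\beta s\langle O\rangle\le Z^{-1}\operatorname{Tr}e^{-\beta(H-sO)}\le Z_{\tilde\mu}/Z\le Cr^{C\lambda^2g}.$$
Choose $\lambda$ with $C\lambda\le\frac12$. ∎

## 5. A supply of short paths

We use the Feynman–Kac representation [1, §6.3]. A configuration consists of $n$ paths $\omega_i:[0,\beta]\to\Lambda$ and a permutation $\pi$ assigning to each path its successor. Its weight is
$$\frac{e^{\beta\mu n}}{n!}\prod_i dp_i\,\mathbb W_{p_i,p_{\pi(i)}}(d\omega_i)\ e^{-\sum_{i<j}U(\omega_i,\omega_j)},\qquad U(\omega,\omega')=g\int_0^\beta v(\omega-\omega')\,dt.$$
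Here $\mathbb W$ is the unnormalized Brownian bridge measure with generator $\Delta$. The total weight is $Z$, and $\mathbb P$ denotes the normalized measure.

Likewise, $Z\gamma(\xi,\eta)$ is the total weight of configurations in which one path starts at $\xi$ without a predecessor and one ends at $\eta$ without a successor.

We use three elementary facts about sparse sets.

- A union of two $\delta$-sparse sets is $4\sqrt\delta$-sparse, because one of them must contain half of $X$.
- If the defining bound holds for all $X$ with mutual distances greater than $r$, the set is $\delta^{c(r)}$-sparse. To see this, pass to a separated subset of $X$.
- Consequently, the $r$-neighbourhood of a $\delta$-sparse set is $(C(r)\delta)^{c(r)}$-sparse.

Let $n_x(t)$ count the paths in $Q_x$ at time $t$, and put
$$T_x=\int_0^\beta n_x(t)\,dt,\qquad T'_x=\int_{\beta/4}^{3\beta/4}n_x(t)\,dt.$$
By (8), $\mathbb E\exp(\sum_{x\in X}T_x)\le e^{C|X|/g}$. With $\tilde\mu=\mu-\frac\mu21_{Q_X}$, Cauchy–Schwarz and (8) give
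$$\mathbb E\,e^{-\frac\mu2\sum_{x\in X}T'_x}=Z^{-1}\operatorname{Tr}\big(e^{-\beta H/2}e^{-\beta H_{\tilde\mu}/2}\big)\le(Z_{\tilde\mu}/Z)^{1/2}\le e^{-c|X|/g}.$$
Markov's inequality now yields constants $c_1,C_1$ such that
$$\{x:T_x>C_1/g\}\ \text{ and }\ \{x:T'_x<c_1/g\}\ \text{ are }e^{-c/g}\text{-sparse}.\tag{9}$$

For $x\sim y$, a *candidate of type $(x,y)$* is a path that starts in $Q_x$, ends in $Q_y$ and stays in $Q_x^2$. An *$(x,y)$-pair* is a candidate of type $(y,x)$ followed by a candidate of type $(x,y)$. Let $N_{xy}$ count these pairs. Distinct $(x,y)$-pairs share no path. Put $\bar g=g\|v\|_\infty$.

**Lemma 6.** Fix a lattice direction, and let $y$ denote the neighbour of $x$ in that direction. For $g\le\varepsilon\le1$, let $\mathcal E_x$ be the event
$$T'_x\ge c_1/g,\qquad T_u\le C_1/g\ \text{ for all }\|u-x\|\le4,\qquad N_{xy}\le\varepsilon/g.$$
If the sites of $X$ have mutual distances greater than $12$, then $\mathbb P(\bigcap_{x\in X}\mathcal E_x)\le(C\varepsilon)^{|X|}$, with $C$ independent of $\varepsilon$.

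*Proof.* Fix $x\in X$, and let $\mathcal G$ be the intersection of the other events. We show that, for $t\in[\beta/4,3\beta/4]$,
$$\mathbb E\big[n_x(t)1_{\mathcal E_x\cap\mathcal G}\big]\le C\,\mathbb E\big[N_{xy}1_{\{N_{xy}\le\varepsilon/g+4\}\cap\mathcal G}\big].\tag{10}$$
Integrating in $t$ gives $\mathbb P(\mathcal E_x\cap\mathcal G)\le C\varepsilon\,\mathbb P(\mathcal G)$, and induction finishes the proof.

The left side of (10) counts configurations with a marked path $\omega$ such that $p=\omega(t)\in Q_x$. Put $\Omega=Q_x^3$. Let $\tau$ be the first exit time from $\Omega$ after $t$, or $\beta$ if there is no exit. Erase $\omega$ on $(t,\tau)$ and retain everything else.

By the strong Markov property, the Wiener weight of the erased piece is $\lambda_{t,p}(d\tau,dp')$. This is the law of the stopping time and place for Brownian motion started at $(t,p)$.

Replace $\omega$ by four consecutive paths:

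1. $\omega|_{[0,t]}$, continued inside $\Omega$ to a point of $Q_y$ at time $\beta$;
2. a candidate of type $(y,x)$;
3. a candidate of type $(x,y)$, ending at some $p''\in Q_y$;
4. a path started at $(0,p'')$ that is stopped by the same rule at $(\tau,p')$ and then follows $\omega$.

We compare the old and new weights with the retained data fixed.

*Wiener weight.* Integrating over the new parts of the first three paths gives at least $c>0$. For each Borel set $S$, the function $(s,q)\mapsto\lambda_{s,q}(S)$ is a nonnegative solution of the backward heat equation in $(-\infty,\beta)\times\Omega$. The interior parabolic Harnack inequality [18] therefore gives $\lambda_{0,p''}\ge c\lambda_{t,p}$, uniformly in the allowed $t,p,p''$. On $\{\tau=\beta\}$ this holds pointwise for the continuous densities.

*Interaction.* Suppose the retained data have some old completion in $\mathcal E_x\cap\mathcal G$. The old interaction is at least that of the retained data. The new interaction exceeds that of the retained data by at most
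$$4\bar g\sum_{\|u-x\|\le4}T_u+6\beta\bar g\le C.$$
The fugacity contributes a factor $e^{3\beta\mu}$.

*Events.* Occupation times outside $\Omega$ do not change. The old path and all four new paths meet $\Omega$, so none belongs to a pair counted in $\mathcal G$. Thus every new configuration lies in $\mathcal G$. It also has $N_{xy}\le\varepsilon/g+4$.

*Counting.* The labelling factors agree, since
$$\frac n{n!}=\frac{(n+3)(n+2)(n+1)n}{(n+3)!}.$$
The retained data and the new pieces can be recovered from the new configuration and its marked middle pair. There are at most $N_{xy}$ choices of that pair. This proves (10). ∎

### Active paths

We add random marks that make the weight of certain paths depend only on their types. The marks are modelled on Edwards–Sokal couplings and Nummelin splitting.

Let $\omega$ be a candidate starting in $Q_x$. For any other path $\omega'$, put
$$\bar U(\omega,\omega')=\begin{cases}\beta\bar g\,1_{\|x-x'\|\le5}&\text{if }\omega'\text{ is a candidate starting in }Q_{x'},\\ \bar g\,|\{t:\omega'(t)\in Q_x^3\}|&\text{if }\omega'\text{ is not a candidate}.\end{cases}$$
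Then $U\le\bar U$. *Link* each such unordered pair independently with probability $1-e^{U-\bar U}$.

Let $P_x$ be the Dirichlet heat kernel of $Q_x^2$ at time $\beta$. Let $\kappa>0$ be its minimum on $\overline Q_x\times\overline Q_y$ for $y\sim x$. Give each candidate starting in $Q_x$ an independent coin, showing heads with probability $\kappa/P_x(\omega(0),\omega(\beta))\ge c$.

A candidate is **active** if it has heads and no links. The **frozen data** $\mathcal F$ consist of all other paths, their marks, and the successor relations among them. We use the following notation.

- $k_{xy}$ is the number of active paths of type $(x,y)$. Also $k_x^+=\sum_yk_{xy}$ and $k_x^-=\sum_yk_{yx}$.
- $\alpha_x$ counts frozen paths ending in $Q_x$ without a frozen successor.
- $\alpha'_x$ counts frozen paths starting in $Q_x$ without a frozen predecessor.
- $m_x(k)=k_x^+-\alpha_x$. Under $\mathbb P$, this counts junctions in $Q_x$ between two active paths.
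- $V_x$ is the sum of $\bar U(\omega,\omega')$ over frozen $\omega'$, for an additional candidate $\omega$ starting in $Q_x$.

The quantities $\alpha_x,\alpha'_x,V_x$ depend only on $\mathcal F$. Call a site $x$ **$A$-good for $k$** if
$$V_x\le A\qquad\text{and}\qquad\frac1{Ag}\le k_{xy},\,k_{yx},\,m_x(k)\le\frac Ag\quad\text{for all }y\sim x.$$

**Lemma 7.** For each $\delta>0$ there is $A\ge1$ such that, for all sufficiently small $g$, the set of sites that are not $A$-good is $\delta$-sparse.

*Proof.* Consider the conditions
$$T_u\le C_1/g\ \text{ for all }\|u-x\|\le8,\qquad N_{xy}>\varepsilon/g\ \text{ for all }y\sim x.\tag{11}$$
By (9) and Lemma 6, the set of sites violating (11) is as sparse as we wish, if first $\varepsilon$ and then $g$ are small.

Condition on the paths, and suppose that (11) holds at $x$. Each candidate spends time $\beta$ near its starting cell. Hence $k_{xy},k_{yx},m_x\le C/g$ and $V_x\le C$. Also $\sum_{\omega'}\bar U(\omega,\omega')\le C$ for each member $\omega$ of an $(x,y)$-pair. So both members of a given pair are active with probability at least $c$.

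For two different pairs, these events share only four link variables, each present with probability at most $\beta\bar g$. Their covariance is therefore at most $4\beta\bar g$. By Chebyshev's inequality, at least $c\varepsilon/(2g)$ of the $(x,y)$-pairs are fully active, except with probability at most $Cg/\varepsilon$. Each such pair contributes to $k_{xy}$, $k_{yx}$ and $m_x$.

These exceptional events are conditionally independent at sites more than $12$ apart. The facts about sparse sets finish the proof. ∎

## 6. Comparison with the Villain model

Let $\xi\in Q_x$ and $\eta\in Q_y$ be as in Theorem 1, and put $\rho=\delta_x-\delta_y$. Taking $C$ large in that theorem ensures that $x\ne y$ and that the set $V$ of Theorem 2 embeds in the discrete torus.

### The weight of the counts

Write $[n]=g^n\,n!$, extended to real $n\ge0$ by the Gamma function. For each site $u$, define
$$W_u(k)=\frac{[k_u^+]\,[k_u^-]}{[m_u(k)]\prod_{u'\sim u}[k_{uu'}]}\exp\Big\{k_u^+\Big(\beta\mu+\log(\kappa\ell^2)-V_u+\frac{\beta\bar g}2-\frac{\beta\bar g}2\sum_{\|u'-u\|\le5}k_{u'}^+\Big)\Big\}.$$
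Set $W_u=0$ if any bracket has a negative argument.

**Lemma 8.** There is a measure $\nu$ on frozen data such that the measures
$$\mathbb Q_\sigma(d\mathcal F,k)=\nu(d\mathcal F)\,1_{\{k^+-k^-=\alpha-\alpha'+\sigma\}}\prod_uW_u(k),\qquad\sigma\in\{0,\rho,-\rho\},$$
have the following properties. The law of $(\mathcal F,k)$ under $\mathbb P$ is $\mathbb Q_0$, and
$$\gamma(\xi,\eta)\ge\ell^{-2}\int m_x\,d\mathbb Q_\rho,\qquad\gamma(\eta,\xi)\ge\ell^{-2}\int m_y\,d\mathbb Q_{-\rho}.\tag{12}$$

*Proof.* For each pair containing an active path, the Boltzmann factor times the probability of no link is $e^{-\bar U}$. This depends on the active path only through its starting cell. Integrating an active path with fixed endpoints, including its coin and fugacity, then gives $e^{\beta\mu}\kappa$. Choosing labels gives $1/\prod k_{uu'}!$, times a factor depending only on $\mathcal F$.

In $Q_u$, the $\alpha_u$ unmatched frozen ends must be joined to active starts. The $\alpha'_u$ unmatched frozen starts must be joined to active ends. The remaining active starts and ends are joined to each other, which requires $m_u=k_u^+-\alpha_u=k_u^--\alpha'_u\ge0$. The number of ways is
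$$\frac{k_u^+!}{m_u!}\cdot\frac{k_u^-!}{m_u!}\cdot m_u!.$$
Integrating the junctions between active paths gives $\ell^{2m_u}$.

The product of these factors is $\prod_uW_u$, up to a factor depending only on $\mathcal F$. In particular, the total power of $g$ in the brackets is $\sum_u\alpha_u$. Absorb that factor, the weight of the frozen data, and $1/Z$ into $\nu$. This proves the first assertion.

For $\gamma(\xi,\eta)$, introduce the same marks. Keep only configurations in which the path starting at $\xi$ and the path ending at $\eta$ are active. Then $\xi$ acts as one more frozen end in $Q_x$, and $\eta$ as one more frozen start in $Q_y$. The constraint acquires the term $\rho$. The number of junctions between active paths in $Q_x$ becomes $m_x-1$, which multiplies the weight by $m_x/\ell^2$. All other factors are unchanged. The second inequality follows by symmetry. ∎

### Extracting Gaussian currents

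Fix a small $\delta$, and take $A$ from Lemma 7. Put $M=\lfloor1/(16Ag)\rfloor$. Orient each edge $e$, and write $\bar e$ for its reverse. For an integer current $t$, define
$$s_e(t)=\max(t_e,-M),\qquad s_{\bar e}(t)=\max(-M-t_e,0).$$
All entries of $s$ are at least $-M$, and
$$s_e-s_{\bar e}=t_e,\qquad|s_e|+|s_{\bar e}|=|t_e|,\qquad0\le s_{\bar e}\le t_e^2/(4M).\tag{13}$$

Extend each $\mathbb Q_\sigma$ by independent integer variables $t_e$, each with probability law proportional to $e^{-gt_e^2/\zeta}$. The constant $\zeta>0$ is chosen below. Change variables from $(k,t)$ to $(k^0,t)$, where
$$k^0=k-s(t).$$
Call $u$ *regular* if every site within distance $5$ of $u$ is $2A$-good for $k^0$. This is a property of $(\mathcal F,k^0)$.

Let $E_u$ be the set of edges with an endpoint within distance $5$ of $u$. The factor $W_u$ depends only on the counts on $E_u$. Each edge belongs to exactly $132$ of the sets $E_u$.

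Suppose that $u$ is regular. On the whole convex set $\{k^0+s:\ s\ge-M\}$, every bracket argument in $W_u$ is at least
$$\frac1{2Ag}-4M\ge\frac1{4Ag}.\tag{14}$$
For $n\ge1$ we have
$$\frac d{dn}\log[n]=\log(gn)+O(1/n),\qquad0\le\frac{d^2}{dn^2}\log[n]\le\frac1n.$$
So the gradient of $\log W_u$ at $k^0$ is $O_A(1)$, and its Hessian is $O_A(g)$ throughout that convex set. Taylor's theorem and (13) give a constant $A'=A'(A)$ and real numbers $b_{u,e}$, depending only on $(\mathcal F,k^0)$, such that for **every** $t$,
$$\Big|\log\frac{W_u(k^0+s(t))}{W_u(k^0)}-\sum_{e\in E_u}b_{u,e}t_e\Big|\le A'g\sum_{e\in E_u}t_e^2.\tag{15}$$

For regular $u$, define
$$\widetilde W_u(t)=W_u(k^0)\exp\sum_{e\in E_u}\big(b_{u,e}t_e-A'gt_e^2\big).$$
By (15),
$$\exp\Big(-2A'g\sum_{e\in E_u}t_e^2\Big)\le\frac{\widetilde W_u(t)}{W_u(k^0+s(t))}\le1.$$

Take independent uniform variables $Y_u\in[0,1]$. *Accept* $u$ if it is regular and $Y_u$ is at most this ratio. Otherwise *reject* it. We use the same rule in all three measures $\mathbb Q_\sigma$. Let $B$ be the set of sites of $V$ within distance $5$ of a rejected site.

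**The set $B$ is $\delta_0$-sparse under $\mathbb Q_0$.** A site $u$ can be rejected only if one of the following holds:

1. some site within distance $5$ of $u$ is not $A$-good for $k$;
2. $|t_e|>M$ for some $e\in E_u$;
3. $Y_u>\exp(-2A'g\sum_{e\in E_u}t_e^2)$.

Lemma 7 controls the first case. For $g\le\zeta$ we have $\mathbb Et_e^2\le C\zeta/g$. The other two cases therefore have total probability at most $C(A^2\zeta g+A'\zeta)$, and they are independent at sites more than $12$ apart. Choose $\delta$, then $\zeta$, then $g_0$ small enough. The facts about sparse sets give the claim.

### Proof of Theorem 1(a)

Call an edge *open* if both its endpoints lie in $V\setminus B$. Let $\mathcal D$ consist of $\mathcal F$, $k^0$, the set of accepted sites, and the values of $t$ on all edges that are not open. Fix $\mathcal D$, and consider the weight of the remaining variables.

An accepted site contributes $\widetilde W_u$. A rejected site contributes $W_u-\widetilde W_u$ if it is regular, and $W_u$ otherwise. In both rejected cases, $E_u$ contains no open edge, so the contribution is constant.

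Thus, in each $\mathbb Q_\sigma$, the weight of the open variables is exactly
$$c(\mathcal D)\,e^{-|t-t_*|^2/2K}\,1_{\{\operatorname{div}t=\sigma_*+\sigma\}},\qquad\frac1{2K}=g\Big(\frac1\zeta+132A'\Big).\tag{16}$$
The constant $c(\mathcal D)$, the real vector $t_*$ and the function $\sigma_*$ depend on $\mathcal D$ but not on $\sigma$. Decrease $g_0$ so that $K\ge K_0$.

Let $\Xi_\sigma(\mathcal D)$ be the sum of (16) over all integer currents on the open edges. We claim that
$$\tfrac12(\Xi_\rho+\Xi_{-\rho})\ge G_B(x,y)\,\Xi_0.\tag{17}$$
This is trivial if the right side vanishes. Otherwise, choose an integer current $t_0$ on the open edges with divergence $\sigma_*$, and apply (1) with $u=t_0-t_*$.

If $G_B(x,y)>0$, then $x$ and $y$ are regular. By (14), $m_x,m_y\ge1/(4Ag)$ for every value of $t$. Now average the two inequalities in (12), use the symmetry of $\gamma$, and integrate (17) over $\mathcal D$. Theorem 2 gives
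$$\gamma(\xi,\eta)\ge\frac1{4A\ell^2g}\,\mathbb E_{\mathbb Q_0}G_B(x,y)\ge\frac1{8A\ell^2g}\,(1+|x-y|)^{-C/K}.$$
By (16), $1/K$ is a constant multiple of $g$. Since $|x-y|$ is comparable to $r$, this proves Theorem 1(a). ∎

## References

1. O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer.
2. V. L. Berezinskii, Sov. Phys. JETP 34 (1972); J. M. Kosterlitz, D. J. Thouless, J. Phys. C 6 (1973).
3. D. S. Fisher, P. C. Hohenberg, *Dilute Bose gas in two dimensions*, Phys. Rev. B 37 (1988).
4. P. C. Hohenberg, *Existence of long-range order in one and two dimensions*, Phys. Rev. 158 (1967).
5. R. Seiringer, D. Ueltschi, *Rigorous upper bound on the critical temperature of dilute Bose gases*, arXiv:0904.0050.
6. A. Deuchert, S. Mayer, R. Seiringer, *The free energy of the two-dimensional dilute Bose gas. I. Lower bound*, Forum Math. Sigma 8 (2020).
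7. F. Haberberger, L. Junge, *A second order upper bound to the free energy of the two dimensional Bose gas*, arXiv:2604.10270.
8. OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.
9. J. Fröhlich, T. Spencer, *The Kosterlitz–Thouless transition in two-dimensional abelian spin systems and the Coulomb gas*, Comm. Math. Phys. 81 (1981).
10. J. Park, W. Wu, *Two dimensional Villain model in the BKT phase*, arXiv:2610.10083.
11. P. Dario, C. Garban, *Phase transitions for the XY model in non-uniformly elliptic and Poisson-Voronoi environments*, arXiv:2311.16546.
12. P. Dario, D. van Engelenburg, C. Garban, *The impact of disorder and non-convex interactions on delocalisation of height functions*, arXiv:2604.24743.
13. J. Madrid, B. Simon, D. R. Wells, *Comparison of Ising models under change of apriori measure*, arXiv preprint (2022).
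14. J. Ginibre, *General formulation of Griffiths' inequalities*, Comm. Math. Phys. 16 (1970).
15. O. Regev, N. Stephens-Davidowitz, *An inequality for Gaussians on lattices*, arXiv:1502.04796.
16. M. Lewin, *Geometric methods for nonlinear many-body quantum systems*, J. Funct. Anal. 260 (2011).
17. O. McBryan, T. Spencer, Comm. Math. Phys. 53 (1977); T. Koma, H. Tasaki, Phys. Rev. Lett. 68 (1992).
18. J. Moser, *A Harnack inequality for parabolic differential equations*, Comm. Pure Appl. Math. 17 (1964).
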